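\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{xcolor}
\usepackage{tcolorbox}
\usepackage{fullpage}
\usepackage{enumitem}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cg}{\mathrm{cong}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\eps}{\varepsilon}

\title{Oblivious Randomized Rounding over Flows\\ and Dynamic Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a dependent rounding scheme for acyclic flows whose concentration is optimal up to polylogarithmic factors. Given only a fractional $s$-$t$ flow $x$, it computes in polynomial time a distribution over paths with marginals exactly $x$. Fix any non-negative weights on the vertices, or more generally any positive semidefinite matrices. With high probability, their total on the random path is at most a polylogarithmic factor above the best worst-case total of any path decomposition of $x$, even one designed for these particular weights.

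The distribution is a random walk with logarithmically many bits of memory. Each memory state carries a slightly perturbed copy of $x$, and the perturbations force the walk to leave every loaded region about as fast as the cuts of $x$ permit.

As a consequence, packing constraints can be added to any dynamic program with a linear recurrence in \emph{polynomial} time and with \emph{polylogarithmic} violation. The framework of Bamas, Li, and Rohwedder needs quasi-polynomial time for such a guarantee. Our constraints may even be semidefinite, and the result extends to bipartite perfect matching and matroid intersection.
\end{abstract}

\section{Introduction}

A dynamic program in which each step calls one smaller subproblem is a path problem in an acyclic graph, and its linear relaxation is the flow polytope. Randomized rounding decomposes a fractional flow into paths and picks one of them~\cite{RT87}. This preserves linear functions in expectation. In a matroid polytope much more is possible: \emph{dependent rounding} preserves the marginals and concentrates all non-negative linear functions~\cite{CVZ10}, and all sums of positive semidefinite matrices~\cite{HO14}, without being told any of them.

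For flows this fails. If $x$ spreads evenly over $k$ disjoint paths of length $k$, then the number of edges used from the first path has mean $1$, but equals $k$ with probability $1/k$. Bamas, Li, and Rohwedder~\cite{BLR26} get around the obstacle with a recursive relaxation that has the constraints built in. For a broad class of dynamic programs they satisfy polynomially many packing constraints up to a factor $n^\eps$ in time $n^{O(1/\eps)}$, and up to a polylogarithmic factor in quasi-polynomial time. In this paper we determine, up to polylogarithmic factors, how much concentration a given flow allows. We then attain it in polynomial time for all functions at once.

Let $G=(V,E)$ be acyclic and let $x$ be a unit $s$-$t$ flow. We delete all edges and vertices without flow, write $x_v$ for the flow through $v$, and set $n=|V|+|E|$. A \emph{load} of dimension $m$ assigns a symmetric positive semidefinite matrix $A_v\in\R^{m\times m}$ to every vertex, with $A_t=0$. We write $A(P)=\sum_{v\in P}A_v$, and $\|A(P)\|$ for its largest eigenvalue. Loads of dimension one are called \emph{scalar} and denoted by $a$. Loads on edges are handled by subdividing.

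\begin{tcolorbox}[colback=gray!10!white,colframe=gray!50!black,title=The Oblivious Flow Rounding Problem]
\textbf{Input:} An acyclic unit $s$-$t$ flow $x$.\\[3pt]
\textbf{Output:} A random $s$-$t$ path $P$ with $\Pr[e\in P]=x_e$ for all $e\in E$, such that for every load $A$ the value $\|A(P)\|$ is small with high probability.
\end{tcolorbox}

The cuts of $x$ limit how small this value can be. Define the \emph{congestion}
\[
\cg_x(A):=\max_{\emptyset\ne U\subseteq V\setminus\{t\}}\frac{\big\|\sum_{v\in U}x_vA_v\big\|}{x(\delta^+(U))}\ .
\]
If $P$ has marginals $x$ and $\|A(P)\|\le\gamma$ always holds, then
\[
\sum_{v\in U}x_vA_v=\E[A(P\cap U)]\preceq\gamma\Pr[P\cap U\neq\emptyset]\cdot\Id\preceq\gamma\, x(\delta^+(U))\cdot\Id\ .
\]
So every decomposition of $x$ contains a path with $\|A(P)\|\ge\cg_x(A)$. Our main result is that one decomposition nearly meets all of these lower bounds.

\begin{theorem}\label{thm:main}
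Let $x$ be an acyclic unit flow and $\delta\in(0,1/2]$. In deterministic time polynomial in the input size and $1/\delta$, we can compute a Markov chain that generates an $s$-$t$ path $P$ with $\Pr[e\in P]=x_e$ for all $e$. There are an event $\mathcal R$ with $\Pr[\mathcal R]\ge1-\delta$ and a number $\alpha=O(\log^{16}(n/\delta))$ such that for every load $A$ of any dimension $m$ and every integer $i\ge1$,
\[
\Pr\big[\mathcal R\text{ and }\|A(P)\|>i\cdot\alpha\log_2(2m)\cdot\cg_x(A)\big]\le2^{-i}.
\]
\end{theorem}

Neither the algorithm nor $\mathcal R$ depends on $A$. Even the existence of such a distribution has a local-to-global consequence. Suppose that each of $k$ scalar loads has \emph{its own} decomposition of $x$ in which it never exceeds $1$. Then a single path keeps all $k$ loads below $O(\log^{16}n\log 2k)$.

\subsection{Applications to packing problems}

Our first application adds a semidefinite packing constraint to Shortest Path.

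\begin{tcolorbox}[colback=gray!10!white,colframe=gray!50!black,title=The Semidefinite $s$-$t$ Path Problem]
\textbf{Input:} A directed graph with $n$ vertices and edges, vertices $s,t$, edge costs $c\ge0$, a budget $C$, and a positive semidefinite matrix $A_e\in\mathbb Q^{m\times m}$ for every edge.\\[3pt]
\textbf{Output:} An $s$-$t$ path $P$ with $c(P)\le C$ and $\sum_{e\in P}A_e\preceq\Id$.
\end{tcolorbox}

\begin{theorem}\label{thm:path}
Let $\eps\in(0,1]$. Given a feasible instance, we can in expected time polynomial in the input size and $1/\eps$ find an $s$-$t$ path $P$ with $c(P)\le(1+\eps)C$ and $\sum_{e\in P}A_e\preceq O(\log^{17}(n/\eps)\log2m)\cdot\Id$.
\end{theorem}

The constraint stands for infinitely many linear ones, one for each unit vector. Diagonal matrices give the Robust $s$-$t$ Path Problem. For that case, Li, Xu, and Zhang~\cite{LXZ24} obtained a polylogarithmic ratio in quasi-polynomial time, and~\cite{BLR26} obtained $n^\eps$ in polynomial time. A nearly logarithmic loss is unavoidable unless NP has quasi-polynomial algorithms~\cite{KZ09}.

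Next we consider the \emph{Additive-DP} model of~\cite{BLR26}. It has a finite, partially ordered set of subproblems with a root $I^\circ$. A base subproblem has one solution in $\Z_{\ge0}^d$. Any other subproblem $I$ offers a list of choices. Choice $K$ contributes a fixed vector in $\Z^d_{\ge0}$ and calls $\ell(I,K)\ge1$ smaller subproblems, whose solutions are added to that vector. The size $\Phi$ is the number of base subproblems plus $\sum_{I,K}(\ell(I,K)+1)$. We say that a recursion tree has \emph{light depth} at most $h$ if one child of every inner node can be marked so that each root-to-leaf path enters at most $h$ unmarked children.

\begin{theorem}\label{thm:dp}
Suppose we are given an Additive-DP, costs $c\in\mathbb Q^d_{\ge0}$, a budget $C$, positive semidefinite matrices $A_1,\dots,A_d\in\mathbb Q^{m\times m}$, an integer $h\ge0$, and $\eps\in(0,1]$. Assume that some solution $\chi$ with $c\T\chi\le C$ and $\sum_i\chi_iA_i\preceq\Id$ has a recursion tree of light depth at most $h$. In expected time $\Phi^{O(h+1)}$ times a polynomial in the input size and $1/\eps$, we can find a solution of cost at most $(1+\eps)C$ that violates the constraint by a factor $O(\log^{17}(\Phi^{h+1}/\eps)\log2m)$.
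\end{theorem}

The textbook recurrences for Knapsack and Longest Common Subsequence have $h=0$, so the time is polynomial. A tree with $\Delta$ nodes always has $h\le\log_2\Delta$, which gives quasi-polynomial time in general. In two respects the theorem is weaker than the result of~\cite{BLR26}. The costs must be non-negative and are preserved only up to $1+\eps$, and the exponent of the logarithm is much larger.

\subsection{Applications to covering problems}

The same distribution is also nearly optimal for hitting sets. For $U\subseteq V\setminus\{t\}$, let $\kappa_x(U)$ be the minimum of $x(\delta^+(U'))$ over all $U\subseteq U'\subseteq V\setminus\{t\}$. No random path with marginals $x$ meets $U$ with probability above $\kappa_x(U)$.

\begin{theorem}\label{thm:hit}
The path of Theorem~\ref{thm:main} satisfies $\Pr[P\cap U\ne\emptyset]\ge(\kappa_x(U)-n\delta)/\alpha$ for every $U\subseteq V\setminus\{t\}$.
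\end{theorem}

By linearity, the path competes with every decomposition of $x$ on every weighted coverage function, up to the factor $\alpha$ and an additive error of $n\delta$ times the total weight.

\subsection{Applications via augmentation}

Problems that are solved by augmenting paths inherit our guarantee.

\begin{tcolorbox}[colback=gray!10!white,colframe=gray!50!black,title=The Semidefinite Matroid Intersection Problem]
\textbf{Input:} Two matroids on $n\ge2$ elements, given by independence oracles, an integer $r$, and a positive semidefinite matrix $A_e\in\mathbb Q^{m\times m}$ for every element.\\[3pt]
\textbf{Output:} A common independent set $J$ with $|J|=r$ and $\sum_{e\in J}A_e\preceq\Id$.
\end{tcolorbox}

\begin{theorem}\label{thm:matroid}
Given a feasible instance, we can in expected polynomial time find a common independent set $J$ with $|J|=r$ and $\sum_{e\in J}A_e\preceq O(\log^{17}n\log^22m)\cdot\Id$.
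\end{theorem}

This covers bipartite perfect matchings and spanning arborescences. For one matroid, such a guarantee follows from the work of Harvey and Olver~\cite{HO14}. For two matroids we are not aware of an earlier polylogarithmic bound under a semidefinite constraint.

\subsection{Overview of our algorithm}

A walk that picks each next edge in proportion to $x$ has the right marginals, but it can linger. If every layer is a long cycle and edges lead one step left or right, then it needs about $w^2$ steps to leave a strip of width $w$. A walk that remembers a direction needs only $w$ steps. We therefore give the walk a \emph{label} from a set of polynomial size.

Each label carries nearly the same share of $x$. The shares differ by small \emph{token flows}, which are added to some label $c$ and subtracted from a neutral label $0$. Where a token flow starts, conservation forces some walks to switch from $0$ to $c$. Where it ends, some walks switch back. A walk cannot switch from $0$ to $c$ twice without switching back in between. So if tokens start inside a region and end only outside it, then the walk must cross between the two at a rate proportional to the token flow. Small congestion is exactly what makes large token flows available.

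We first handle a list of $k$ scalar loads. Every state $z$ gets a vector $W(z)\in\R^k$, the conditional expectation of the exponentiated loads collected before $z$. Our regions are clusters of these vectors at logarithmically many scales, and each scale has one coordinate of the label. Loads make $\E\|W\|^2$ grow. They also create tokens, and the tokens force $W$ to move far along the walk. Apart from the growth, $W$ is a reverse martingale, so this movement decreases $\E\|W\|^2$. We show that the decrease pays for the growth.

The construction proceeds layer by layer, so the loads may be revealed online. To make it oblivious, we feed it its own worst case. For every state, an online routing algorithm finds a load that nearly maximizes the expected future load from this state. Controlling these polynomially many loads controls all others.

\subsection{Related works}

Dependent rounding goes back to pipage rounding~\cite{AS04} and to~\cite{GKPS06}. For matchings and matroid intersection, the scheme of~\cite{CVZ11} gives concentration at the price of scaling down the marginals, so it does not produce perfect matchings. Closest to our scheme is the rounding of Rohwedder and Zenklusen~\cite{RZ26}. It also builds a path from left to right with exact marginals, but it starts from a Sherali--Adams type solution and has the trade-off of~\cite{BLR26}. Rohwedder~\cite{Roh26} recently obtained a subpolynomial ratio in polynomial time for Submodular Orienteering. He lists Robust $s$-$t$ Path and Robust Bipartite Perfect Matching among the problems that share this trade-off. Reductions from matchings and matroid intersection to path problems appear in~\cite{BLR26,CRSVZ26}.

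The flows that certify small congestion are those of the Gavish--Graves formulation~\cite{GG78}. They resemble the flow relaxation of Directed Steiner Tree, whose integrality gap is polynomial~\cite{LL22}. Memory was used to speed up Markov chains in~\cite{CLP99,DHN00}, and oblivious single-source routing in balanced digraphs was studied in~\cite{EMPS16}. We also borrow standard tools: online routing~\cite{AAP93}, ball carving~\cite{LS93}, dyadic rebuilding~\cite{BS80}, round-or-cut~\cite{CFLP00}, matrix multiplicative weights~\cite{AK07}, and the classical martingale arguments of L\'epingle, Meyer, Khasminskii, and Rademacher--Menshov.

\subsection{Overview of the paper}

Section~\ref{sec:reduction} reduces oblivious rounding to rounding with online loads. Section~\ref{sec:construction} builds the walk and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:tails} derives Theorems~\ref{thm:main} and~\ref{thm:hit}. The remaining applications are in Sections~\ref{sec:packing} and~\ref{sec:augmentation}.

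\section{Reduction from Oblivious Flow Rounding to online loads}\label{sec:reduction}

A scalar load $a$ is \emph{routable} if there is a vector $f\in\R^E$ with
\begin{equation}\label{eq:route}
0\le f\le x\qquad\text{and}\qquad f(\delta^+(v))=f(\delta^-(v))+a_vx_v\quad\text{for all }v\ne t .
\end{equation}
By the max-flow min-cut theorem, this is equivalent to $\cg_x(a)\le1$. A routable load has $a_v\le1$ and $\sum_va_vx_v\le1$. A matrix load has $\cg_x(A)\le1$ if and only if $(u\T A_vu)_v$ is routable for every unit vector $u$.

\subsection{Lifted walks}

Let $T=2^H$ be the least power of two with $T\ge2|V|$. Put $s$ in layer $0$, $t$ in layer $T$, and the other vertices in distinct even layers between them, in topological order. Subdivide the edges so that each one joins consecutive layers $V_\tau$ and $V_{\tau+1}$. Loads are extended by zero, which preserves routability. The graph now has no parallel edges. Its size has grown only polynomially, and we still call it $n$. Note that $T\le n$.

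A \emph{lifted walk} is a Markov chain $Z_0,\dots,Z_T$ on \emph{states} $(v,\sigma)$, where $\sigma$ belongs to a set $\Sigma$ of \emph{labels}. The vertex of $Z_\tau$ lies in $V_\tau$, and these vertices form an $s$-$t$ path $P$. The \emph{mass} $\mu(z)$ is the probability of visiting $z$. The load of a state is the load of its vertex. The core of Theorem~\ref{thm:main} is the following statement about expectations.

\begin{theorem}\label{thm:green}
Let $\delta\in(0,1/2]$. In time polynomial in the input size and $1/\delta$, we can compute a lifted walk with marginals $x$, a set of \emph{regular} states, and a number $1\le\gamma=O(\log^{14}(n/\delta))$ with two properties. With probability at least $1-\delta$, all visited states are regular. For every regular state $z$ in layer $\tau$ and every routable load $a$,
\[
\E\Big[\sum_{\tau'\ge\tau}a(Z_{\tau'})\ \Big|\ Z_\tau=z\Big]\le\gamma .
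\]
\end{theorem}

We derive it from a result on \emph{online loads}. Here we have $k$ scalar loads $a^j$ with known rational weights $\pi_j>0$ that sum to $1$. The transition probabilities are fixed layer by layer. Once they are fixed up to layer $\tau$, we learn $a^j_v$ for $v\in V_\tau$ and $f^j_e$ for the edges leaving $V_\tau$. These values may depend on the probabilities fixed so far. We are promised that $f^j$ routes $a^j$ as in~\eqref{eq:route}. Nothing is sampled during this process.

\begin{theorem}\label{thm:online}
Let $\xi\in(0,1/2]$ and $\lambda=\lceil\log_2(n/\xi)\rceil$. There are a label set $\Sigma$ of size $Q=\poly(n/\xi)$ and a number $\eta=\Omega(\lambda^{-12})$, both independent of the loads, such that the following holds. For any online loads we can, in time polynomial in the input size and $1/\xi$, build a lifted walk with marginals $x$ and declare some states \emph{active}, so that
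\begin{enumerate}[label=(\alph*),nosep]
\item $\frac78x_v/Q\le\mu(v,\sigma)\le\frac98x_v/Q$ for all states;
\item with probability at least $1-\xi$, the states $Z_0,\dots,Z_{T-1}$ are all active;
\item $\sum_j\pi_j\,\E\big[2^{\eta\,\hat a^j(P)}\big]\le2$.
\end{enumerate}
Here $\hat a^j(z)=a^j(z)$ if $z$ is active, $\hat a^j(z)=0$ otherwise, and $\hat a^j(P)=\sum_{\tau<T}\hat a^j(Z_\tau)$.
\end{theorem}

\subsection{Finding the worst load of a state}

\begin{proof}[Proof of Theorem~\ref{thm:green} from Theorem~\ref{thm:online}]
Set $\xi=\delta/(2n^2)$, $\mu_0=\xi/(nQ)$, and $\beta=\lceil\log_2(2T/\mu_0)\rceil=O(\lambda)$. We use one load $a^z$ for each state $z=(v,\sigma)$ with $v\ne t$, and give it the weight $\pi_z=x_v/(QT)$. If $\mu(z)<\mu_0$, the load is zero. Otherwise let $\tau$ be the layer of $z$. The load is zero before this layer. For $w\ne t$ in layer $\tau$ or later, put
\[
g(w)=\Pr[w\in P\mid Z_\tau=z]/x_w\le1/\mu_0 .
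\]
This number is known once the walk has been built up to the layer of $w$.

We keep edge prices $\ell_e$, initially $1/T$, and process the vertices $w$ in the order of their layers. While some $w$-$t$ path $p$ has $\ell(p)<g(w)$, we let $u=\min_{e\in p}x_e$, send $u/\beta$ units of flow along $p$, and multiply $\ell_e$ by $1+u/x_e$ for every $e\in p$. Let $f^z$ be the total flow, and let $a^z_wx_w$ be the amount sent from $w$. The flow on the edges leaving a layer is final once that layer is processed, so this is an online load.

A price is raised only while it is below $1/\mu_0$. Hence $2^{\beta f^z_e/x_e}/T\le\ell_e\le2/\mu_0$, which gives $f^z\le x$. Every iteration doubles some price, so there are at most $n\beta$ iterations.

The sum $\sum_ex_e\ell_e$ starts at $1$ and grows by $u\,\ell(p)<u\,g(w)$ in each iteration. At the end, every $w$-$t$ path has price at least $g(w)$. Let $a$ be any routable load, and decompose its flow into paths to $t$. Summing over the vertices $w$ from layer $\tau$ on, we get
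\begin{equation}\label{eq:worst}
\E\Big[\sum_{\tau'\ge\tau}a(Z_{\tau'})\ \Big|\ Z_\tau=z\Big]=\sum_wa_wx_wg(w)\le\sum_ex_e\ell_e\le1+\beta\,\E[a^z(P)\mid Z_\tau=z].
\end{equation}

Call a state $z$ in layer $\tau<T$ regular if $\mu(z)\ge\mu_0$ and, conditioned on $Z_\tau=z$, the event in~(b) fails with probability at most $1/T$. All states at $t$ are regular. The states that violate the first condition have total mass at most $\xi$. By Markov's inequality, those that violate the second have mass at most $T\xi$ in each layer. So an irregular state is visited with probability at most $\xi+T^2\xi\le\delta$.

Let $z$ be regular. By~(c) and Jensen's inequality, $\pi_z\,\mu(z)\,2^{\eta\E[\hat a^z(P)\mid Z_\tau=z]}\le2$. By~(a), $\pi_z\ge8\mu_0/(9T)$. Since $a^z(P)\le T$ always holds, we obtain
\[
\E[a^z(P)\mid Z_\tau=z]\le\eta^{-1}\log_2(3T/\mu_0^2)+1=O(\lambda^{13}).
\]
Together with~\eqref{eq:worst}, this proves the theorem.
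\end{proof}

\section{Constructing the walk}\label{sec:construction}

This section and the next prove Theorem~\ref{thm:online}. We write $d^j_v=a^j_vx_v$. On $\R^k$ we use the inner product $\langle y,y'\rangle=\sum_j\pi_jy_jy'_j$ and its norm. The all-ones vector $\one$ has norm $1$.

\subsection{Parameters and weights}

Set
\[
b=50\lambda,\qquad q=Hb,\qquad\Lambda=32b,\qquad R=2T/\xi,\qquad r_i=\Lambda^{i-2}/T .
\]
Let $S$ be the least integer with $r_{S+1}\ge R$. Then $2\le S=O(\lambda)$. The numbers $1,\dots,S$ are the \emph{scales}. The labels are $\Sigma=\{0,1,\dots,q\}^S$. By minimality, $\Lambda^{S-2}<2T^2/\xi\le2^{2\lambda+1}$, and therefore
\[
Q\le\Lambda^{2S}<\Lambda^42^{4\lambda+2}=\poly(n/\xi)\qquad\text{and}\qquad nQ<2^b .
\]
Finally, let
\[
\zeta=\frac1{8qS},\qquad K=2^{17}S^3q^2\Lambda^4H=O(\lambda^{12}),\qquad\eta=\frac1{6K}.
\]

The walk starts at $s$ with a uniformly random label. For a state $z$ in layer $\tau$, define $W(z)\in\R^k$ by
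\[
W_j(z)=\E\Big[\prod_{\tau'<\tau}\big(1+\eta\,\hat a^j(Z_{\tau'})\big)\ \Big|\ Z_\tau=z\Big].
\]
We call $z$ \emph{active} if $\|W(z)\|\le R$. Both notions depend only on the earlier layers. Note that $W(z)\ge\one$. Let $Y_\tau$ be the set of the vectors $W(z)$ of all states in layer $\tau$. In particular, $Y_0=\{\one\}$.

\subsection{Clustering the weights}

\begin{lemma}\label{lem:cover}
Let $Y$ be a set of fewer than $2^b$ points in a metric space and let $D>0$. We can efficiently partition $Y$ into clusters and give each cluster one of $b$ colors, such that each cluster lies within distance $bD$ of one of its points, its \emph{center}, and distinct clusters of the same color are at distance more than $D$.
\end{lemma}
\begin{proof}
We use one round per color. While unclustered points are available in the current round, pick one of them. Let $N_\ell$ be the set of available points within distance $\ell D$ of it. Choose the least $\ell\ge0$ with $|N_{\ell+1}|\le2|N_\ell|$, and note that $\ell<b$. Make $N_\ell$ a cluster and postpone $N_{\ell+1}\setminus N_\ell$ to the next round. Each round clusters at least half of the remaining points, so $b$ rounds suffice.
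\end{proof}

For an integer $\theta\ge1$, let $2^{\nu(\theta)}$ be the largest power of two dividing $\theta$, and let $\theta^-=\theta-2^{\nu(\theta)}$. The \emph{checkpoints} of $\tau$ are $\tau,\tau^-,(\tau^-)^-,\dots,0$. Thus $\theta\ge1$ is a checkpoint of $\tau$ exactly when $\tau$ lies in $L(\theta):=[\theta,\theta+2^{\nu(\theta)})$. For fixed $\nu$, the intervals $[\theta^-,\theta+2^\nu)$ with $\nu(\theta)=\nu$ are pairwise disjoint.

For each layer $1\le\theta<T$ and each scale $i$, we apply Lemma~\ref{lem:cover} to $Y_\theta$ with $D=13r_i$. A resulting cluster $B$ has scale $i$, has a center $y_B$, and is \emph{alive} at the times in $L(\theta)$. Its \emph{color} is the pair formed by $\nu(\theta)$ and its color from the lemma. We identify this pair with a number in $\{1,\dots,q\}$. Clusters of one color that are alive at the same time come from the same layer. Hence:
\begin{equation}\label{eq:sep}
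\text{distinct clusters of scale $i$ and equal color, alive at the same time, are more than $13r_i$ apart.}
\end{equation}

Every active state $z$ in a layer $\tau<T$ gets a \emph{chain} of clusters. Start with $y_0=W(z)$ and $\theta_0=\tau$. For $i=1,2,\dots$, let $\theta_i$ be the smallest checkpoint of $\theta_{i-1}$ with $\dist(y_{i-1},Y_{\theta_i})\le3r_i$. It exists because $y_{i-1}\in Y_{\theta_{i-1}}$.
\begin{itemize}[nosep]
\item If $\theta_i=0$, set $y_i=\one$ and stop.
\item Otherwise, take the point of $Y_{\theta_i}$ nearest to $y_{i-1}$, with ties broken by a fixed order. Let $B_i(z)$ be its cluster of scale $i$ in layer $\theta_i$, and let $y_i$ be the center of this cluster.
\end{itemize}

\begin{lemma}\label{lem:chain}
The chain stops by step $S+1$, and $\|y_i-y_{i-1}\|\le r_{i+1}/2$ at every step. If $B=B_i(z)$ comes from layer $\theta$, then $B$ is alive at time $\tau$,
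\[
\dist(W(z),B)\le4r_i,\qquad\text{and}\qquad\dist(W(z),Y_{\theta^-})>2r_i .
\]
\end{lemma}
\begin{proof}
We have $\|y_i-y_{i-1}\|\le3r_i+13br_i\le r_{i+1}/2$. Summing gives $\|y_{i-1}-W(z)\|\le r_i$. The point $y_{i-1}$ is within $3r_i$ of $B$. By the minimality of $\theta_i$, it is more than $3r_i$ away from $Y_{\theta^-}$. This gives both distance bounds. The cluster is alive because $\theta$ is a checkpoint of $\tau$. If the chain reaches step $S+1$, then $\|y_S-\one\|\le r_{S+1}+\|W(z)\|\le2r_{S+1}$, so $\theta_{S+1}=0$.
\end{proof}

If a chain contains a cluster $B$ of scale $i$, then its next point $y_{i+1}$ depends only on $B$. We call this point $y_B^+$ and define
\[
p_{B,j}=\frac1{2k}\left\lceil\frac{k\,\pi_j\,(y_B-y_B^+)_j^2}{r_{i+2}^2}\right\rceil,\qquad F_B=\sum_jp_{B,j}f^j,\qquad d_B(v)=\sum_jp_{B,j}d^j_v .
\]
The rounding serves only to keep numbers short. Since $\|y_B-y_B^+\|\le r_{i+2}$, we have $\sum_jp_{B,j}\le1$. Therefore
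\begin{equation}\label{eq:FB}
F_B\le x,\qquad F_B(\delta^+(v))=F_B(\delta^-(v))+d_B(v),\qquad\pi_j(y_B-y_B^+)_j^2\le2r_{i+2}^2\,p_{B,j}.
\end{equation}

\subsection{Tokens and moves}

A \emph{fiber} of scale $i$ is a set $\phi$ of $q+1$ labels that agree outside coordinate $i$. We write $\phi[c]$ for its member whose $i$-th coordinate is $c$. The fiber is \emph{tight} at $v$ if $\|W(v,\phi[c])-W(v,\phi[0])\|\le r_i$ for all $c$.

For each cluster $B$ and each fiber $\phi$ of the same scale, we will define a \emph{token flow} $h_{B,\phi}\in\R^E_{\ge0}$. With $c(B)$ denoting the color of $B$, the flow of label $\sigma$ is
\begin{equation}\label{eq:lift}
x^\sigma_e=\frac{x_e}Q+\sum_{(B,\phi):\ \phi[c(B)]=\sigma}h_{B,\phi}(e)-\sum_{(B,\phi):\ \phi[0]=\sigma}h_{B,\phi}(e).
\end{equation}

A \emph{move} at a vertex transfers a given mass from one label to another. For each $v\in V_\tau$ with $\tau<T$, each scale $i$, and each fiber $\phi$ of scale $i$, we define the following moves of scale $i$. Here $B$ ranges over the clusters of scale $i$, and $c=c(B)$ in the first two rules.
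\begin{description}
\item[Release.] If $B$ is not alive at time $\tau$, or if $\dist(W(v,\phi[c]),B)>6r_i$, move mass $h_{B,\phi}(\delta^-(v))$ from $\phi[c]$ to $\phi[0]$ and discard these tokens. Otherwise keep the tokens.
\item[Pick-up.] If $\phi$ is tight at $v$ and $B=B_i(v,\sigma)$ for at least one active state with $\sigma\in\phi$, move mass $\zeta d_B(v)/Q$ from $\phi[0]$ to $\phi[c]$. Create the same amount of tokens for $(B,\phi)$.
\item[Swap.] If $\phi$ is not tight at $v$, choose one $c$ with $\|W(v,\phi[c])-W(v,\phi[0])\|>r_i$. Move mass $\zeta x_v/Q$ from $\phi[c]$ to $\phi[0]$, and the same mass from $\phi[0]$ to $\phi[c]$.
\end{description}
The kept and the created tokens of $(B,\phi)$ are spread over $\delta^+(v)$ in proportion to $F_B$. This defines $h_{B,\phi}$ on these edges.

In state $z=(v,\sigma)$, the walk makes at most one move. A move out of $\sigma$ is chosen with probability equal to its mass divided by $\mu(z)$. If the resulting label is $\sigma'$, the walk then follows an edge $e\in\delta^+(v)$ with probability proportional to $x_e^{\sigma'}$, and arrives with label $\sigma'$.

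By Lemma~\ref{lem:chain} and tightness, a pick-up for a cluster $B$ from layer $\theta$ satisfies
\begin{equation}\label{eq:pick}
\dist(W(v,\phi[0]),B)\le5r_i,\qquad\dist(W(v,\phi[0]),Y_{\theta^-})>r_i,\qquad\dist(W(v,\phi[c]),B)\le6r_i .
\end{equation}

\begin{lemma}\label{lem:valid}
The walk is well defined. For every edge $e=(v,w)$ with $v\in V_\tau$, the following hold.
\begin{enumerate}[label=(\roman*),nosep]
\item $h_{B,\phi}(e)\le\zeta F_B(e)/Q\le\zeta x_e/Q$.
\item If $h_{B,\phi}(e)>0$ and $B$ has scale $i$ and color $c$, then $B$ is alive at time $\tau$ and $\dist(W(v,\phi[c]),B)\le6r_i$. For each $\phi$ and $c$, there is at most one such $B$.
\item The walk traverses $e$ with label $\sigma$ with probability $x^\sigma_e$, and $\frac78x_e/Q\le x^\sigma_e\le\frac98x_e/Q$.
\item In each state $(v,\sigma)$, a mass of at least $\frac34x_v/Q$ makes no move. Consequently, $\Pr[Z_\tau=(v,\sigma),\,Z_{\tau+1}=(w,\sigma)]\ge x_e/(2Q)$.
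\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $\tau$. At $s$ all fibers are tight and all chains are empty, so there are no moves and no tokens.

By~\eqref{eq:FB}, the tokens of $(B,\phi)$ leaving $v$ amount to at most $\zeta(F_B(\delta^-(v))+d_B(v))/Q=\zeta F_B(\delta^+(v))/Q$. This gives~(i). Part~(ii) holds for kept tokens by the release rule, and for created tokens by Lemma~\ref{lem:chain} and~\eqref{eq:pick}. Uniqueness follows from~\eqref{eq:sep}. A label lies in $S$ fibers, and each of them contributes at most $q$ non-zero terms to~\eqref{eq:lift}. As $Sq\zeta=1/8$, the bounds in~(iii) follow.

Within one fiber, at most $2\zeta x_v/Q$ leaves a label $\phi[c]$ with $c\neq0$, namely releases and one swap. At most $q\zeta x_v/Q$ leaves $\phi[0]$, namely one swap or one pick-up per color. So at most $x_v/(8Q)$ leaves any state. By induction, $\mu(v,\sigma)=x^\sigma(\delta^-(v))\ge\frac78x_v/Q$. Hence the moves are feasible, and~(iv) holds because $\frac34\cdot\frac79\ge\frac12$.

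Finally, a release cancels the terms of the discarded tokens in~\eqref{eq:lift}. A pick-up adds the terms of the created tokens, and a swap changes no mass. So after the moves, label $\sigma$ has mass $x^\sigma(\delta^+(v))$, which completes~(iii).
\end{proof}

Since $\sum_\sigma x_e^\sigma=x_e$, the walk has marginals $x$. Part~(a) of Theorem~\ref{thm:online} follows from~(iii).

There are polynomially many states, clusters, and fibers, and $W$ is computed by a forward recursion. Distances can be compared through their squares. The vectors $W$ affect the token flows only through such comparisons and through the $p_{B,j}$, which are multiples of $1/(2k)$. A token amount is a sum of values $\zeta d_B(v)/Q$, each multiplied by at most one ratio $F_B(e)/F_B(\delta^+(w))$ per layer. These amounts have a common denominator of polynomial length. The same then holds for the transition probabilities and for $W$. So the construction takes polynomial time.

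\section{Analysis of the walk}\label{sec:analysis}

Write $W_\tau=W(Z_\tau)$. The quantity that drives the growth of the weights is
\[
\Gamma=\sum_{\tau<T}\E\Big[\sum_j\pi_j\,\hat a^j(Z_\tau)\,W_j(Z_\tau)^2\Big].
\]
We will show that $\Gamma\le K(1+\eta\Gamma)$. For $r>0$, let $N_r$ be the largest number of intervals $\tau_1<\tau_1'\le\tau_2<\tau_2'\le\cdots$ with $\|W_{\tau_\ell'}-W_{\tau_\ell}\|>r$ for all $\ell$. We call such intervals \emph{$r$-jumps}.

\subsection{The weights make few jumps}

\begin{lemma}\label{lem:jumps}
We have $\E\|W_\tau\|^2\le1+3\eta\Gamma$ for all $\tau$, and $r^2\,\E[N_r]\le16+64\eta\Gamma$ for all $r>0$.
\end{lemma}
\begin{proof}
Let $\Delta_\tau\ge0$ be the vector with entries $\eta\,\hat a^j(Z_\tau)W_j(Z_\tau)$. Put $\tilde W_\tau=W_\tau+\Delta_\tau$ and $D_\tau=\tilde W_\tau-W_{\tau+1}$. By the Markov property, $W_{\tau+1}=\E[\tilde W_\tau\mid Z_{\tau+1},\dots,Z_T]$. So the $D_\tau$ are martingale differences in reverse time, and
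\[
\E\|W_{\tau+1}\|^2+\E\|D_\tau\|^2=\E\|\tilde W_\tau\|^2\le\E\|W_\tau\|^2+3\,\E\langle\Delta_\tau,W_\tau\rangle .
\]
Since $\sum_\tau\E\langle\Delta_\tau,W_\tau\rangle=\eta\Gamma$, summing gives the first claim, and also $\sum_\tau\E\|D_\tau\|^2\le1+3\eta\Gamma$.

Next, $\sum_{\tau'\le\tau}\Delta_{\tau'}=\tilde W_\tau-\one+\sum_{\tau'<\tau}D_{\tau'}$. The last sum has mean zero given $Z_\tau$, and $\tilde W_\tau\le2W_\tau$. Hence
\[
\E\Big\|\sum_\tau\Delta_\tau\Big\|^2\le2\sum_\tau\E\Big\langle\Delta_\tau,\sum_{\tau'\le\tau}\Delta_{\tau'}\Big\rangle\le2\sum_\tau\E\langle\Delta_\tau,\tilde W_\tau\rangle\le4\eta\Gamma .
\]

We have $W_{\tau+1}-W_\tau=\Delta_\tau-D_\tau$. So over an $r$-jump, either the $\Delta$'s or the $D$'s sum to a vector of norm more than $r/2$. Because the $\Delta$'s are non-negative, there are at most $4\|\sum_\tau\Delta_\tau\|^2/r^2$ jumps of the first kind.

For the second kind, consider the reverse martingale $M_\tau=\sum_{\tau'\ge\tau}D_{\tau'}$, with $M_T=0$. Let $\rho_0=T$, and let $\rho_{\ell+1}$ be the largest $\tau<\rho_\ell$ with $\|M_\tau-M_{\rho_\ell}\|>r/4$, as long as one exists. These are stopping times in reverse time. By orthogonality of martingale increments, the expected number of times $\rho_1,\rho_2,\dots$ is at most $16\,\E\|M_0\|^2/r^2$. Suppose that $\tau<\tau'$ and $\|M_\tau-M_{\tau'}\|>r/2$. Let $\rho_\ell$ be the smallest stopping time that is at least $\tau'$. Then $\|M_{\tau'}-M_{\rho_\ell}\|\le r/4$, so $\|M_\tau-M_{\rho_\ell}\|>r/4$, and $\rho_{\ell+1}$ lies in $[\tau,\tau')$. Thus each jump of the second kind contains its own stopping time. Altogether, $r^2\,\E[N_r]\le16\eta\Gamma+16(1+3\eta\Gamma)$.
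\end{proof}

\subsection{Moves force jumps}

Fix a scale $i$. Let $\Pi_i$ be the total mass of its pick-ups. Let $\Xi_i$ be the total mass of its swaps, counting only the direction towards $\phi[0]$. These are the expected numbers of such moves made by the walk.

\begin{lemma}\label{lem:moves}
$\Pi_i+\Xi_i\le(H+4)\,\E[N_{r_i/2}]$.
\end{lemma}
\begin{proof}
Write $r=r_i$.

\emph{Swaps.} Consider a swap at $v\in V_\tau$ in the fiber $\phi$. The mass $\zeta x_v/Q$ that moves from $\phi[c]$ to $\phi[0]$ continues with the same distribution as the larger mass that stays at $\phi[0]$. The weight vectors of these two states are more than $r$ apart. So the weight vector of any next state is more than $r/2$ away from one of them. Hence, with probability at least $\zeta x_v/Q$, the walk is in $\{v\}\times\phi$ at time $\tau$ and $\|W_{\tau+1}-W_\tau\|>r/2$. For fixed $\tau$, these events are disjoint for different pairs $(v,\phi)$. This gives $\Xi_i\le\E[N_{r/2}]$.

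\emph{Crowded releases.} Call a release of a cluster $B'$ at $(v,\phi[c])$ \emph{crowded} if $W(v,\phi[c])$ is within $6r$ of another cluster $B$ of scale $i$ and color $c$, and both clusters are alive at that time. Let $e=(u,v)$ be an edge that carries the released tokens. By Lemma~\ref{lem:valid}(ii), $W(u,\phi[c])$ is within $6r$ of $B'$. By~\eqref{eq:sep}, the transition from $(u,\phi[c])$ to $(v,\phi[c])$ is therefore an $r$-jump. By parts~(i) and~(iv) of the lemma, its probability is at least $h_{B',\phi}(e)$. By part~(ii), each transition is charged for only one cluster of scale $i$. So crowded releases have total mass at most $\E[N_r]$.

\emph{Pick-ups.} Fix a run of the walk. Suppose it makes a pick-up at time $\tau$ for a cluster $B$ of scale $i$ and color $c$ from layer $\theta$. Then $\tau\in L(\theta)$, and coordinate $i$ of the label becomes $c$. It stays $c$ until the next move of scale $i$. Let $\tau'$ be the time of that move, if there is one. We distinguish three cases.
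\begin{enumerate}
\item There is no such move, or $\tau'\notin L(\theta)$. For each $\theta$, at most one pick-up is of this type. Since $W_{\theta^-}\in Y_{\theta^-}$, the interval $[\theta^-,\tau]$ is an $r$-jump by~\eqref{eq:pick}. For a fixed value of $\nu(\theta)$, these intervals are disjoint. So there are at most $H\cdot N_r$ such pick-ups.
\item We have $\tau'\in L(\theta)$, and the move is a swap or a crowded release. Distinct pick-ups have distinct times $\tau'$. So the expected number of such pick-ups is at most $\Xi_i+\E[N_r]$.
\item We have $\tau'\in L(\theta)$, and the move is a release that is not crowded. The released cluster $B'$ has color $c$ and was alive at time $\tau'-1\in L(\theta)$. So it comes from layer $\theta$ and is still alive at time $\tau'$. By the release rule, $\dist(W_{\tau'},B')>6r$. It follows that $\dist(W_{\tau'},B)>6r$, either because $B=B'$ or because the release is not crowded. As $\dist(W_\tau,B)\le5r$ by~\eqref{eq:pick}, the interval $[\tau,\tau']$ is an $r$-jump. These intervals do not overlap, so there are at most $N_r$ such pick-ups.
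\end{enumerate}
Thus $\Pi_i\le(H+2)\E[N_r]+\Xi_i$. The lemma follows because $N_r\le N_{r/2}$.
\end{proof}

\subsection{Moves pay for the growth}

\begin{proof}[Proof of Theorem~\ref{thm:online}]
Let $z=(v,\sigma)$ be an active state with $v\neq t$. Its chain writes $W(z)$ as a sum of at most $S+2$ vectors:
\[
W(z)=\one+(y_0-y_1)+\sum_i\big(y_{B_i(z)}-y^+_{B_i(z)}\big).
\]
By Cauchy--Schwarz, Lemma~\ref{lem:chain}, \eqref{eq:FB}, and $d^j_v\le x_v$,
\[
\sum_j\pi_jd^j_v\,W_j(z)^2\le(S+2)\Big(\sum_j\pi_jd^j_v+x_vr_2^2+2\sum_ir_{i+2}^2\,d_{B_i(z)}(v)\Big).
\]
Since $\mu(z)\le\frac98x_v/Q$, we can bound $\Gamma$ by multiplying the right side by $9/(8Q)$ and summing over all such states.

After division by $Q$, the first term in the parentheses sums to at most $1$, because $\sum_vd^j_v\le1$. The second sums to at most $Tr_2^2\le1$. For the third, fix $i$, $v$, and a fiber $\phi$ of scale $i$. Each of its $q+1$ states contributes at most $1/\zeta$ times the mass of a move in this fiber. If the fiber is tight, this move is the pick-up for $B_i(z)$. Otherwise it is the swap, as $d_B(v)\le x_v$. Using $r_{i+2}=\Lambda^2r_i$, we get
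\[
\Gamma\le\frac98(S+2)\Big(2+\frac{2(q+1)\Lambda^4}\zeta\sum_{i=1}^Sr_i^2(\Pi_i+\Xi_i)\Big).
\]
By Lemmas~\ref{lem:jumps} and~\ref{lem:moves}, $r_i^2(\Pi_i+\Xi_i)\le4(H+4)(16+64\eta\Gamma)\le1280H(1+\eta\Gamma)$. Also, $\frac98(S+2)\le3S$ and $2(q+1)/\zeta\le32q^2S$. Hence $\Gamma\le K(1+\eta\Gamma)$.

Since $\eta K=1/6$, we obtain $\Gamma\le6K/5$. By Lemma~\ref{lem:jumps}, $\E\|W_\tau\|^2\le2$ for all $\tau$. Markov's inequality now bounds the probability of an inactive state among $Z_0,\dots,Z_{T-1}$ by $2T/R^2\le\xi$. This is~(b). For~(c), we use $1+u\ge2^u$ on $[0,1]$:
\[
\sum_j\pi_j\,\E\big[2^{\eta\hat a^j(P)}\big]\le\E\langle\one,W_T\rangle\le\big(\E\|W_T\|^2\big)^{1/2}\le2 .\qedhere
\]
\end{proof}

\section{From expectations to concentration}\label{sec:tails}

Consider the walk of Theorem~\ref{thm:green}, and let $\mathcal R$ be the event that all visited states are regular. From here on, $\|\cdot\|$ is again the spectral norm of a matrix.

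\begin{lemma}\label{lem:tails}
Let $A$ be a load of dimension $m$ with $A_v\preceq\Id$ for all $v$. Suppose that
\begin{equation}\label{eq:future}
\E\Big[\sum_{\tau'\ge\tau}A(Z_{\tau'})\ \Big|\ Z_\tau=z\Big]\preceq\gamma'\cdot\Id
\end{equation}
for every regular state $z$. Let $\beta=\gamma'(H+1)(1+H\ln m)$. Then $\Pr[\mathcal R\text{ and }\|A(P)\|>i(2\beta+1)]\le2^{-i}$ for every integer $i\ge1$.
\end{lemma}
\begin{proof}
Let $A_\tau=A(Z_\tau)$ if $Z_\tau$ is regular, and $A_\tau=0$ otherwise. For these matrices, \eqref{eq:future} holds at every state, since we can wait for the next regular state and use the Markov property. We claim that from any state, the sum of the remaining matrices $A_\tau$ has expected norm at most $\beta$.

Start the walk at that state, set the earlier $A_\tau$ to zero, and let $\mathcal F_\tau$ be the history of this walk up to time $\tau$. Let $u$ be a unit top eigenvector of $\sum_\tau A_\tau$, and let $\rho_\tau=\E[uu\T\mid\mathcal F_\tau]$. This is a martingale of positive semidefinite matrices of trace one, and
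\[
\E\Big\|\sum_\tau A_\tau\Big\|=\sum_{\tau<T}\E\tr(A_\tau\rho_\tau).
\]
Put $M_0=\rho_0^{1/2}$ and $M_\theta=\rho_\theta^{1/2}-\rho_{\theta^-}^{1/2}$ for $1\le\theta<T$. Then $\rho_\tau^{1/2}$ is the sum of the $M_\theta$ over the at most $H+1$ checkpoints of $\tau$. By Cauchy--Schwarz, $\rho_\tau\preceq(H+1)\sum_{\theta\le\tau}M_\theta^2$. As $M_\theta$ is determined by $\mathcal F_\theta$, we get
\[
\E\Big\|\sum_\tau A_\tau\Big\|\le(H+1)\sum_\theta\E\tr\Big(M_\theta^2\sum_{\tau\ge\theta}A_\tau\Big)\le(H+1)\gamma'\sum_\theta\E\tr M_\theta^2 .
\]

For positive semidefinite $\rho,\rho'$ of trace one, where the range of $\rho'$ contains that of $\rho$, we have
\[
\tr(\rho^{1/2}-\rho'^{1/2})^2\le\tr\rho(\ln\rho-\ln\rho').
\]
To see this, apply $(\sqrt p-\sqrt{p'})^2\le p\ln(p/p')-p+p'$ to all pairs of eigenvalues, and weight each pair by the squared inner product of the eigenvectors.

Let $e_\tau=-\E\tr(\rho_\tau\ln\rho_\tau)\in[0,\ln m]$. The inequality and the martingale property give $\E\tr(\rho_\tau^{1/2}-\rho_{\tau'}^{1/2})^2\le e_{\tau'}-e_\tau$ for $\tau'\le\tau$. In particular, $e_\tau$ is non-increasing. For each of the $H$ values of $\nu(\theta)$, the intervals $[\theta^-,\theta]$ are disjoint. Hence $\sum_\theta\E\tr M_\theta^2\le1+H\ln m$, which proves the claim.

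Now cut the walk into phases. A phase ends as soon as the sum of its matrices $A_\tau$ has norm above $2\beta$. By the claim, each phase is completed with conditional probability at most $1/2$. The sum of any phase has norm at most $2\beta+1$. If $\mathcal R$ holds and $\|A(P)\|>i(2\beta+1)$, then at least $i$ phases are completed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $A\ne0$ and scale so that $\cg_x(A)=1$. Then $A_v\preceq\Id$, and $u\T Au$ is routable for every unit vector $u$. Theorem~\ref{thm:green} holds for all routable loads at once, so~\eqref{eq:future} holds with $\gamma'=\gamma$. Lemma~\ref{lem:tails} gives the theorem with $\alpha=5\gamma(H+1)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
A maximum flow from $U$ to $t$ under the capacities $x$ gives a routable load $a$ that is supported on $U$ and has $\E[a(P)]=\kappa_x(U)$. We always have $a(P)\le|U|\le n$, with $n$ the size of the original graph. So the load collected in regular states has expectation at least $\kappa_x(U)-n\delta$. None of it is collected before the first visit to $U$, and from that visit on its expectation is at most $\gamma$. Thus $\gamma\Pr[P\cap U\ne\emptyset]\ge\kappa_x(U)-n\delta$, and $\gamma\le\alpha$.
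\end{proof}

\section{Applications with packing constraints}\label{sec:packing}

\subsection{Semidefinite $s$-$t$ Path}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Delete the edges with $A_e\not\preceq\Id$. Make the graph acyclic by taking $n+1$ time-indexed copies of each vertex, with free waiting at $t$. Subdivide each copy of an edge $e$ by a vertex of load $A_e$. Every path in this graph is a walk in the input graph, which contains a path of no larger cost and load.

Let $\mathcal K$ be the polytope of unit flows $x$ with $c\T x\le C$ and
\begin{equation}\label{eq:cut}
\sum_{v\in U}x_v\,u\T A_vu\le x(\delta^+(U))
\end{equation}
for all $U\not\ni t$ and all $u\in\frac1{4nm}\Z^m$ of Euclidean norm at most $1$. These inequalities have polynomial encoding length. A feasible path lies in $\mathcal K$, because it must leave $U$ if it meets $U$.

We run the ellipsoid method on $\mathcal K$~\cite{GLS88}. Given a point $x$, we first check the flow and cost constraints. We then apply Theorem~\ref{thm:green} with $\delta=\eps/8$, and compute for each regular state $z$ the matrix $Y(z)$ on the left of~\eqref{eq:future}.

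Suppose that $Y(z)\not\preceq2\gamma\,\Id$ for some $z$. Gaussian elimination finds a vector $u$ with $u\T Y(z)u>2\gamma\,u\T u$. We scale it to norm between $0.9$ and $1$ and round its entries towards zero onto the grid. As $Y(z)\preceq n\,\Id$, the rounding changes the quadratic form by at most $1/2$, so still $u\T Y(z)u>\gamma$. By Theorem~\ref{thm:green}, the load $u\T Au$ is not routable. A minimum cut computation then finds a violated inequality~\eqref{eq:cut}, which we return.

Since $\mathcal K$ is not empty, after polynomially many steps we reach a flow $x$ with $c\T x\le C$ and $Y(z)\preceq2\gamma\,\Id$ for all regular $z$. We sample $P$ from its walk. By Lemma~\ref{lem:tails} with $i=\lceil\log_2(8/\eps)\rceil$, the load is within the claimed bound with probability at least $1-\eps/4$. By Markov's inequality, $c(P)\le(1+\eps)C$ with probability at least $\eps/2$. We repeat the sampling until both hold.
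\end{proof}

For $k$ scalar constraints the ellipsoid method is not needed. The unit flow $x$, together with one flow~\eqref{eq:route} per constraint, forms a linear program of polynomial size. By Theorem~\ref{thm:main}, its solutions can be rounded with polylogarithmic violation.

\subsection{Additive-DPs}

\begin{proof}[Proof of Theorem~\ref{thm:dp}]
We evaluate the recursion with a stack, and call the marked child last. A stack item is either a subproblem or a tuple $(I,K,i^*,i)$. The tuple says that choice $K$ was made for $I$, that child $i^*$ is marked, and that child $i$ is next. There are $O(\Phi^2)$ items. We build a graph whose vertices are the stacks of height at most $h+1$. Its edges act on the top item as follows.
\begin{itemize}[nosep]
\item A base subproblem is removed. This edge carries its solution vector.
\item Any other subproblem $I$ is replaced by $(I,K,i^*,1)$, for any $K$ and $i^*$. This edge carries the fixed vector of the choice.
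\item A tuple $(I,K,i^*,i)$ with $i\le\ell(I,K)$ is replaced by $(I,K,i^*,i+1)$. If $i\ne i^*$, child $i$ is then pushed on top.
\item A tuple $(I,K,i^*,\ell(I,K)+1)$ is replaced by child $i^*$.
\end{itemize}
Edges of the last two types carry the zero vector. The stack grows only when an unmarked child is called. So the paths from the stack $(I^\circ)$ to the empty stack are the recursion trees with a marking that witnesses light depth at most $h$. The vectors along such a path sum to the solution. We give an edge with vector $\chi$ the cost $c\T\chi$ and the matrix $\sum_i\chi_iA_i$. The graph has size $\Phi^{O(h+1)}$, and Theorem~\ref{thm:path} applies.
\end{proof}

\section{Applications via augmentation}\label{sec:augmentation}

Let $\mathcal I_1,\mathcal I_2$ be the independent sets of the two matroids, and let $J\in\mathcal I_1\cap\mathcal I_2$. The \emph{exchange graph} of $J$ has the following edges, for $y\in J$ and $z\notin J$:
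\[
\begin{array}{ll}
(s,z)\text{ if }J+z\in\mathcal I_1,&\qquad(y,z)\text{ if }J-y+z\in\mathcal I_1,\\[2pt]
(z,t)\text{ if }J+z\in\mathcal I_2,&\qquad(z,y)\text{ if }J-y+z\in\mathcal I_2 .
\end{array}
\]
We use two classical facts~\cite{Cun86,Sch03}.
\begin{itemize}
\item If $P$ is an $s$-$t$ path in this graph, then we can efficiently find a common independent set of size $|J|+1$ inside $J\cup P$. This is the usual augmentation step, applied to the matroids restricted to $J\cup P$.
\item If $J^*$ is a common independent set with $F=|J^*|-|J|>0$, then there are $F$ internally disjoint $s$-$t$ paths whose inner vertices lie in the symmetric difference of $J$ and $J^*$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
Let $J^*$ be a feasible solution. Let $\alpha=O(\log^{17}n\log2m)$ be an integer that bounds the violation in Theorem~\ref{thm:path} for exchange graphs and $\eps=1$. We choose it so that $\alpha\ge8(1+\ln n)$. Start with $J=\emptyset$ and the matrix $Y=0$. We will maintain $0\preceq Y\preceq\ln(\mathrm em)\,\Id$.

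While $F=r-|J|>0$, compute a rational matrix $X$ with $\exp(Y)\preceq X\preceq2\exp(Y)$. Twice the Taylor polynomial of degree $O(\log2m)$ will do. In the exchange graph, give each edge entering an element $z\notin J$ the matrix $A_z$ and the cost $\tr(XA_z)$. All other edges get zero. The $F$ disjoint paths above have total load at most $\Id$, and hence total cost at most $\tr X$. So one of them has load at most $\Id$ and cost at most $\tr(X)/F$.

Theorem~\ref{thm:path} finds a path $P$ whose load $L$ satisfies $L\preceq\alpha\,\Id$ and $\tr(XL)\le2\tr(X)/F$. We augment $J$ inside $J\cup P$ and replace $Y$ by $Y+L/\alpha$. By the Golden--Thompson inequality and $\exp(L/\alpha)\preceq\Id+2L/\alpha$,
\[
\tr\exp(Y+L/\alpha)\le\tr\exp(Y)+\frac2\alpha\tr(XL)\le\Big(1+\frac8{\alpha F}\Big)\tr\exp(Y).
\]
Each value $F=r,\dots,1$ occurs once. Hence $\tr\exp(Y)\le m\exp(8(1+\ln n)/\alpha)\le\mathrm em$ throughout, which maintains the bound on $Y$. Every element of the final set $J$ contributed its matrix to one of the loads $L$. Therefore $\sum_{e\in J}A_e\preceq\alpha Y\preceq\alpha\ln(\mathrm em)\,\Id$.
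\end{proof}

\end{document}
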